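# Smoothness and non-analyticity of the speed of biased random walks on Galton–Watson trees

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $v(\lambda)$ be the speed of the $\lambda$-biased random walk on a supercritical Galton–Watson tree with finite mean offspring $m$. Lyons, Pemantle and Peres asked whether $v$ is real-analytic. We show that the answer is negative. For almost every offspring law on $\{a,\dots,b\}$, where $1\le a<b$, the speed is analytic on $(0,a)$ and at no point of $[a,m)$. On the other hand, for every supercritical offspring law with finite mean, with or without leaves, $v$ is infinitely differentiable and of Gevrey class $2$ on the whole interval where it is positive.

*AMS subject classification:* 60K37, 60J80, 26E10.

## 1. Introduction

The velocity of a particle driven through a disordered medium is a function of the driving field, and a loss of analyticity of this function usually signals a change of regime. Disorder can also produce much weaker singularities, caused by rare atypical regions. These were discovered by Griffiths [G] for diluted ferromagnets. We show that such singularities occur inside the ballistic phase of the $\lambda$-biased random walk on a Galton–Watson tree, and that they fill an interval.

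The speed $v(\lambda)$ of this walk is positive exactly on an interval $(\lambda_c,m)$ [LPP1]. In their list of open problems, Lyons, Pemantle and Peres asked whether $v$ is monotone in the absence of leaves, and whether it is real-analytic [LPP2, §2]. We treat the second question. For the first, see for example [BFS, SWX].

Let us recall what is known about regularity. The Einstein relation at $\lambda=m$ was proved in [BHOZ]. Aïdékon [A] expressed $v$ in terms of escape probabilities. Assuming exponential moments, Bowditch and Tokushige [BT1] proved that $v$ is differentiable on $(\sqrt{\lambda_c},m)$, and they expected the same on $(\lambda_c,m)$. Analyticity on $(\lambda_c,m)$ was later claimed in [BT2], but that paper was retracted. Our results show that its statement is false. Recently Nagel [N] proved differentiability for a variant with vertices of infinite degree.

Faggionato and Salvi [FS] study the analogous question for biased walks on $\mathbb Z$. They write the inverse velocity as the average of an explicit series and read its regularity off that series. In this way they obtain analyticity outside at most two points. Series of the same kind enter Aïdékon's formula as resistances (see (5.5)), but there they stand in denominators. One therefore has to study complex zeros, and these approach the real axis. The main difficulty is to prove that the resulting poles survive both the average over the tree and the quotient in the formula for $v$.

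The paper is organized as follows. Section 2 introduces the model and Section 3 contains the results. Theorem 3.2 gives smoothness on $(\lambda_c,m)$ under a first moment assumption only. Theorem 3.3, the main result, states that for almost every offspring law in suitable finite-dimensional families the speed is nowhere analytic on an explicit interval. In Examples 3.4 and 3.5 the two theorems determine the set of analyticity exactly.

In Section 4 we show that the speed is holomorphic in the offspring law, uniformly for real $\lambda$. This is in the spirit of Peres' theorem on Lyapunov exponents [P]. In Section 5 we expand around the regular tree, and in Section 6 we prove that the coefficients have poles arbitrarily close to the real axis. Section 7 transfers this fact to almost every offspring law. That step uses a classical principle from the theory of separately analytic functions [S]; Pérez-Marco [PM] used a similar dichotomy for normal forms. The appendices contain a lemma from potential theory and the proof of Theorem 3.2.

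## 2. Model

### 2.1. Biased random walks on Galton–Watson trees

Let $p=(p_k)_{k\ge0}$ be an offspring law with generating function $f=f_p$, mean $m=m(p)$ and extinction probability $q$. Whenever we speak of the speed we make the following assumption.

**Assumption 2.1.** $1<m<\infty$.

Take a Galton–Watson tree with root $e$ and add a parent $e_*$ to the root. Given $\lambda>0$, the walk $(X_n)$ starts at $e$ and is reflected at $e_*$. From any other vertex with $\nu$ children, it jumps to the parent with probability $\lambda/(\lambda+\nu)$ and to each child with probability $1/(\lambda+\nu)$.

Set $\lambda_c:=f'(q)$ if $p_0>0$, and $\lambda_c:=0$ otherwise. Write $|x|$ for the generation of $x$. By [LPP1], almost surely on survival $|X_n|/n$ converges to a constant $v(\lambda)=v_p(\lambda)$, which is positive if and only if $\lambda\in(\lambda_c,m)$.

### 2.2. Escape probabilities

Let $\beta$ be the probability, given the tree, that the walk never visits $e_*$. If $\beta_1,\dots,\beta_\nu$ are the same quantities for the subtrees of the children of $e$, then
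$$\beta=\frac{S}{\lambda+S},\qquad S:=\beta_1+\dots+\beta_\nu. \tag{2.1}$$
The probability $\beta^{(n)}$ of reaching generation $n$ before $e_*$ is obtained by iterating (2.1) from $\beta^{(0)}=1$, and $\beta^{(n)}\downarrow\beta$. In particular $\beta$ is non-increasing in $\lambda$. For $\lambda<m$ we have $\beta>0$ almost surely on survival [L]. We put $\varphi(s):=\mathbb E[e^{-s\beta}]$.

## 3. The asymptotic velocity $v(\lambda)$

Let $\beta_0,\beta_1,\dots$ be independent copies of $\beta$. With the convention $0/0=0$, set
$$A_k(\lambda):=\mathbb E\Big[\frac{\beta_0}{\lambda-1+\beta_0+\dots+\beta_k}\Big].$$

**Proposition 3.1** ([A, Theorem 1.1 and Lemma 4.2]). *For $\lambda\in(f'(q),m)$ we have $A_0<\infty$ and*
$$v(\lambda)=\frac{\sum_kp_k(k-\lambda)A_k(\lambda)}{\sum_kp_k(k+\lambda)A_k(\lambda)}. \tag{3.1}$$

For $\lambda>1$, exchangeability gives
$$(k+1)A_k=1-(\lambda-1)F_k, \tag{3.2}$$
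where
$$F_k:=\mathbb E\Big[\frac1{\lambda-1+\beta_0+\dots+\beta_k}\Big]=\int_0^\infty e^{-(\lambda-1)s}\varphi(s)^{k+1}\,ds. \tag{3.3}$$

We first state what holds for all laws. Let $m_1:=\max\{1,\min\{k:p_k>0\}\}$.

**Theorem 3.2.** *The speed is $C^\infty$ on $(\lambda_c,m)$. For each compact $J\subset(\lambda_c,m)$ there is $C$ such that*
$$\sup_J|v^{(i)}|\le C^{i+1}(i!)^2\qquad\text{for all }i\ge0. \tag{3.4}$$
*Moreover, $v$ is analytic on $(\lambda_c,m_1)$.*

The proof is given in Appendix B.

A *simplex of offspring laws* is the convex hull $\mathcal P$ of $N+1$ affinely independent laws with finite mean. Affine coordinates identify $\mathcal P$ with a subset of $\mathbb R^N\subset\mathbb C^N$, and "almost every" refers to Lebesgue measure on $\mathbb R^N$. We write $\delta_k$ for the point mass at $k$.

**Theorem 3.3.** *Let $1\le a<b$ be integers, and let $\mathcal P$ be a simplex of offspring laws having $\delta_a$ and $\delta_b$ among its vertices. For almost every $p\in\mathcal P$ with $m(p)>a$, the function $v_p$ is analytic at no point of $[a,\min\{b,m(p)\})$. If $\mathcal P$ is the segment from $\delta_a$ to $\delta_b$, the exceptional laws form a set of Hausdorff dimension zero.*

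The proof occupies Sections 4–7.

### 3.1. Examples with nowhere analytic velocity

**Example 3.4.** Let $\mathcal P$ consist of all laws on $\{a,\dots,b\}$. For almost every $p\in\mathcal P$, the speed is smooth on $(0,m)$, and it is analytic at $\lambda\in(0,m)$ if and only if $\lambda<a$. In particular, take $p_1=\varepsilon$ and $p_2=1-\varepsilon$. For all $\varepsilon\in(0,1)$ outside a set of Hausdorff dimension zero, $v$ is analytic on $(0,1)$ and nowhere on $[1,2-\varepsilon)$.

**Example 3.5.** Let $p^*$ be any law satisfying Assumption 2.1, possibly unbounded and with leaves. Choose $b>m(p^*)$ and let $\mathcal P$ be the convex hull of $p^*,\delta_1,\delta_b$. For almost every supercritical $p\in\mathcal P$, the speed is analytic on $(\lambda_c,1)$ and nowhere on $[1,m)$. Hence laws with this behavior are dense in total variation.

**Remark 3.6.** On the regular tree $v_{\delta_b}(\lambda)=(b-\lambda)/(b+\lambda)$, so the singularities are due to the disorder. Our method does not decide whether a prescribed non-degenerate law, such as $p_1=p_2=1/2$, is exceptional.

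## 4. Dependence on the offspring law

Let $\ell^\infty$ be the space of bounded complex sequences $x=(x_i)_{i\ge1}$, with supremum norm $\|x\|$. Set
$$\tilde x(s):=e^{-s}\sum_{i\ge1}x_i\frac{s^i}{i!},\qquad \varphi_x(s):=e^{-s}+\tilde x(s).$$
If $\|x\|<1$, then $|\varphi_x(s)|<1$ for $s>0$. Let $\Gamma_i$ be a sum of $i$ independent exponential variables of mean one, and define
$$\Psi_{p,\lambda}(x)_i:=\mathbb E\big[f_p\big(\varphi_x(\Gamma_i/\lambda)\big)\big].$$
These coordinates are holomorphic and uniformly bounded on the open unit ball. Hence $\Psi_{p,\lambda}$ is a holomorphic map from that ball to $\ell^\infty$. It is affine in $p$, so it is also defined for $p\in\mathbb C^N$.

Let $M=M(p,\lambda)$ be given by $M_i:=\mathbb E[(1-\beta)^i]$, so that $\varphi=\varphi_M$. By (2.1),
$$(1-\beta)^i=(1+S/\lambda)^{-i}=\mathbb E\big[e^{-S\Gamma_i/\lambda}\mid S\big].$$
Thus $\Psi$ describes the action of (2.1) on moments. In particular $\Psi(M)=M$, and $\Psi^n(0)$ is the moment sequence of $1-\beta^{(n)}$. (The equation $\Psi(M)=M$ is the extinction equation for the multi-type branching process of edge local times, cf. [AR].)

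Put $\omega_i:=1-M_i$. The derivative of $\Psi$ at $M$ is the positive operator
$$(Lx)_i=\mathbb E\big[f'\big(\varphi(\Gamma_i/\lambda)\big)\,\tilde x(\Gamma_i/\lambda)\big].$$

**Lemma 4.1.** *Fix $p$ and $\Lambda\in(0,m)$. There is $c\in(0,1)$ such that, coordinatewise and for all $\lambda\in(0,\Lambda]$,*
$$c\le\omega\le1,\qquad L\omega\le(1-c)\omega,\qquad 0\le M-\Psi^n(0)\le (1-c)^n/c.$$

*Proof.* The function $\chi(y):=1-f(y)-f'(y)(1-y)$ is decreasing and positive on $[0,1)$, because $f$ is strictly convex. Since $\tilde\omega=1-\varphi$,
$$\omega_i-(L\omega)_i=\mathbb E\big[\chi\big(\varphi(\Gamma_i/\lambda)\big)\big].$$
Now $\varphi(s)$ is non-increasing in $s$ and non-decreasing in $\lambda$. So the right-hand side is at least its value $c$ at $i=1$, $\lambda=\Lambda$. We have $c>0$ because $\mathbb P(\beta>0)>0$ at $\Lambda$. This gives the first two claims.

By convexity of $f$, we have $0\le M-\Psi^{n+1}(0)\le L(M-\Psi^n(0))$. Since $M\le\omega/c$, the last claim follows. ∎

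**Proposition 4.2.** *Let $I\subset(1,\infty)$ be a compact interval such that $\mathcal P_I:=\{p\in\mathcal P:m(p)>\max I\}$ is non-empty. There is a connected open set $\Omega\subset\mathbb C^N$ containing $\mathcal P_I$ with the following properties.*

1. *For each $\lambda\in I$, the functions $M$, $F_k$ and $v$ extend holomorphically in $p$ to $\Omega$. The extension of $v$ is continuous in $\lambda$ and satisfies $|v|\le2$.*
2. *For $p^0\in\mathcal P_I$, the iterates $\Psi_{p,\lambda}^n(M(p^0,\lambda))$ converge to $M(p,\lambda)$, uniformly for $p$ in a complex neighborhood of $p^0$.*

*Proof.* Fix $p^0\in\mathcal P_I$ and write $M^0:=M(p^0,\lambda)$. Apply Lemma 4.1 to $p^0$ with $\Lambda=\max I$. All constants below are independent of $\lambda\in I$.

The norm $\|x\|_\omega:=\sup_i|x_i|/\omega_i$ lies between $\|x\|$ and $\|x\|/c$, and $L$ has norm at most $1-c$ with respect to it. Moreover $\|M^0\|\le1-c$. By Cauchy's estimates there are $\eta\in(0,c/2)$ and $\eta'>0$ such that, for $|p-p^0|<\eta'$, the derivative of $\Psi_{p,\lambda}$ has norm at most $1-c/2$ on
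$$\mathcal B:=\{x:\|x-M^0\|_\omega\le\eta\},$$
and $\|\Psi_{p,\lambda}(M^0)-M^0\|_\omega\le c\eta/2$. Hence $\Psi_{p,\lambda}$ is a contraction of $\mathcal B$.

Choose $n_0$ with $\|\Psi^{n_0}_{p^0,\lambda}(0)-M^0\|_\omega\le\eta/2$. The intermediate iterates have supremum norm at most $1-c$. After decreasing $\eta'$, Cauchy's estimates therefore give $\Psi^{n_0}_{p,\lambda}(0)\in\mathcal B$. It follows that
$$M(p,\lambda):=\lim_n\Psi^n_{p,\lambda}(0)$$
exists uniformly on $\{|p-p^0|<\eta'\}\times I$, and that (2) holds. This definition does not depend on $p^0$, and it agrees with the previous one for offspring laws. The limit is holomorphic in $p$. Its coordinates are continuous in $\lambda$, since those of the iterates are by dominated convergence.

Extend $F_k$ and $A_k$ by (3.2)–(3.3) with $\varphi=\varphi_M$. Then $|(k+1)A_k|\le2$. So the two sums in (3.1) are uniformly bounded, holomorphic in $p$ and continuous in $\lambda$. At $p^0$ the denominator is bounded below on $I$, and $|v|\le1$. Decreasing $\eta'$ again, the denominator does not vanish and $|v|\le2$.

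Let $\Omega$ be the union of these balls. It is connected because $\mathcal P_I$ is convex. ∎

## 5. Expansion around the regular tree

Fix $1\le a<b$ and set $p^\varepsilon:=(1-\varepsilon)\delta_b+\varepsilon\delta_a$. For real $\lambda\in(a,b)$, Proposition 4.2 gives an expansion
$$F_k(p^\varepsilon,\lambda)=\sum_{j\ge0}F_{k,j}(\lambda)\,\varepsilon^j$$
near $\varepsilon=0$. In this section we continue $F_{a,j}$ and $F_{b,j}$ to complex $\lambda$. Throughout, $U$ is an open disc centered at some $\lambda_0\in(a,b)$, with closure contained in $\{\operatorname{Re}\lambda>a,\ |\lambda|<b\}$.

### 5.1. Trees with finitely many defects

A *configuration* is a tree, with a cyclic order of the edges at each vertex, in which all vertices have degree $b+1$ except for finitely many of degree $a+1$. The latter are called *defects*. A *rooted configuration* also has a distinguished oriented edge, whose tail is the root $o$. Both are considered up to isomorphism. Thus a rooted configuration is an ordered tree in which $o$ has $a+1$ or $b+1$ children and every other vertex has $a$ or $b$ children.

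A finite metric space is *admissible* if it is the set of defects of a configuration, with the graph distance $d$. Subsets of admissible sets are admissible, since a defect can be removed by attaching $b-a$ full $b$-ary trees to it.

On the domain $\mathcal H:=\{\operatorname{Re}\lambda>0,\ |\lambda|<b^2\}$ define
$$\rho:=\frac{\sqrt\lambda}{b},\qquad g:=\frac b{b^2-\lambda},\qquad\gamma:=\frac{(b-a)(b-\lambda)}{b^2-\lambda}.$$
The function $1-\gamma=(ab+(b-a-1)\lambda)/(b^2-\lambda)$ does not vanish on $\mathcal H$. For a finite set $D$ of vertices and a vertex $y$, put
$$K_D:=\mathrm{Id}-\gamma\big(\rho^{d(x,x')}\big)_{x,x'\in D},\qquad w_y:=\big(\rho^{d(x,y)}\big)_{x\in D}. \tag{5.1}$$
Since $K_D(b)=\mathrm{Id}$, the zeros of $\det K_D$ are isolated. If $y\in D$, then $\gamma w_y$ is the column of $\mathrm{Id}-K_D$ with index $y$. Therefore
$$\gamma^2\,w_y^{\mathsf T}K_D^{-1}w_y=K_D^{-1}(y,y)-1-\gamma\qquad(y\in D). \tag{5.2}$$

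For a rooted configuration $\mathbf t$ and real $\lambda\in(1,b)$, let $\beta(x)$ be the escape probability of the subtree at $x$, and set
$$G_{\mathbf t}(\lambda):=\Big(\lambda-1+\sum_{x\text{ child of }o}\beta(x)\Big)^{-1}.$$

**Lemma 5.1.** *Let $D$ be the set of defects of $\mathbf t$. Whenever $K_D$ is invertible,*
$$G_{\mathbf t}=g\,\big(1+\gamma\,w_o^{\mathsf T}K_D^{-1}w_o\big). \tag{5.3}$$
*In particular $G_{\mathbf t}$ extends meromorphically to $\mathcal H$, and*
$$G_{\mathbf t}=\frac g\gamma\big(K_D^{-1}(o,o)-1\big)\qquad\text{if }o\in D. \tag{5.4}$$

*Proof.* Complete $\mathbf t$ to the $(b+1)$-regular tree $\mathbb T$ by attaching $b-a$ full $b$-ary trees to each defect. The adjacency operator $\mathrm{Adj}$ of $\mathbb T$ has norm $2\sqrt b$. Hence $H:=\lambda+b-\sqrt\lambda\,\mathrm{Adj}$ is invertible on $\ell^2(\mathbb T)$. Direct substitution shows that $H^{-1}(x,y)=g\rho^{d(x,y)}$.

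For $x\ne o$, put $h(x):=1-\beta(x)$ on $\mathbf t$ and $h(x):=\lambda/b$ on $\mathbb T\setminus\mathbf t$. The full $b$-ary tree has escape probability $1-\lambda/b$. With $\kappa:=(b-a)(1-\lambda/b)=\gamma/g$, the recursion (2.1) becomes
$$\frac\lambda{h(x)}=\lambda+b-\sum_{y\text{ child of }x\text{ in }\mathbb T}h(y)-\kappa\mathbf 1_D(x).$$

Define $\psi(o):=G_{\mathbf t}$, and $\psi(y):=\psi(x)h(y)/\sqrt\lambda$ when $y$ is a child of $x$. Then $\psi\in\ell^2$, since $h=\lambda/b$ outside a finite set and $b\rho^2<1$. The last display and the definition of $G_{\mathbf t}$ give $H\psi=\mathbf 1_o+\kappa\mathbf 1_D\psi$. Thus
$$\psi(x)=g\rho^{d(x,o)}+\gamma\sum_{y\in D}\rho^{d(x,y)}\psi(y).$$
Restricting to $D$ yields $K_D\,\psi|_D=g\,w_o$. Taking $x=o$ then gives (5.3), and (5.4) follows from (5.2). ∎

### 5.2. Complex zeros

Define the countable sets
$$Z_j:=\{\lambda\in U:\det K_D(\lambda)=0\text{ for some admissible }D\text{ with }|D|\le j\}.$$
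Since $\gamma\neq1$, we have $Z_0=Z_1=\emptyset$.

**Lemma 5.2.** *There is $j$ such that $Z_j\ne\emptyset$.*

*Proof.* Let the root of $\mathbf t$ have $b+1$ children. Let each vertex of generation $i\ge1$ have $\nu_i$ children, where $\nu_i=a$ for $n<i\le n+\ell$ and $\nu_i=b$ otherwise. At a child of the root, $R:=1/\beta$ is given by the one-dimensional series
$$R=1+\sum_{i\ge1}\frac{\lambda^i}{\nu_1\cdots\nu_i}=\frac b{b-\lambda}+\Big(\frac\lambda b\Big)^n\Big(\Big(\frac\lambda a\Big)^\ell-1\Big)\Big(\frac b{b-\lambda}+\frac a{\lambda-a}\Big). \tag{5.5}$$
Moreover $G_{\mathbf t}=R/((\lambda-1)R+b+1)$.

Take $n:=\lfloor\ell\log(\lambda_0/a)/\log(b/\lambda_0)\rfloor$. Along a subsequence of $\ell\to\infty$, the numbers $(\lambda_0/b)^n(\lambda_0/a)^\ell$ have a positive finite limit. Substitute $\lambda=\lambda_0e^{z/(n+\ell)}$. Then $(\lambda-1)R+b+1$ converges, locally uniformly in $z$, to $C_1+C_2e^z$ with $C_1,C_2>0$.

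This limit has zeros. By Hurwitz's theorem, $(\lambda-1)R+b+1$ vanishes at a point of $U$ for some large $\ell$. At that point $R\ne0$, so $G_{\mathbf t}$ has a pole. By (5.3), $\det K_D$ vanishes there. ∎

**Lemma 5.3.** *Let $D_n$ be admissible sets of the same cardinality, with $\det K_{D_n}(\lambda_n)=0$ and $\lambda_n\to\lambda\in U$. Along a subsequence, $D_n$ splits into clusters such that distances within a cluster are constant and distances between clusters tend to infinity. At least one cluster $D$ satisfies $\det K_D(\lambda)=0$. In particular, each $Z_j$ is closed in $U$.*

*Proof.* Number the points of $D_n$, and pass to a subsequence along which each distance is constant or diverges. Since $|\rho(\lambda)|<1$, the matrices $K_{D_n}(\lambda_n)$ converge to a block diagonal matrix whose blocks correspond to the clusters. Its determinant is zero. ∎

### 5.3. Continuation of the coefficients

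Given $j$ and $\lambda_1\in U$, let $\mathcal R_j(\lambda_1)$ be the set of rooted configurations whose set of defects $D$ satisfies
$$o\in D,\qquad|D|=j+1,\qquad\det K_D(\lambda_1)=0.$$
By Lemma 5.3, this set is finite if $\lambda_1\notin Z_j$. Below, an *extension* of $F_{k,j}$ is a function which agrees with it at all but countably many real points of $U$.

**Proposition 5.4.** *On $U\setminus Z_j$, the function $F_{b,j}$ has a holomorphic extension and $F_{a,j}$ has a meromorphic extension. For every $\lambda_1\in U\setminus Z_j$, the difference*
$$F_{a,j}-\sum_{\mathbf t\in\mathcal R_j(\lambda_1)}G_{\mathbf t}$$
*is holomorphic at $\lambda_1$.*

*Proof.* For $k\in\{a,b\}$, let $\mathbb T_k$ be the ordered tree in which $o$ has $k+1$ children and all other vertices have $b$ children. Given a finite set $Y\subset\mathbb T_k\setminus\{o\}$, delete the last $b-a$ children of each vertex of $Y$, together with their descendants. Call the resulting rooted configuration $\mathbf t(Y)$, and put
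$$\Delta_Y:=\sum_{Y'\subset Y}(-1)^{|Y\setminus Y'|}G_{\mathbf t(Y')}.$$

Let $\mathbf Y$ contain each vertex of generations $1,\dots,n$ independently with probability $\varepsilon$. By inclusion–exclusion, $\mathbb E[G_{\mathbf t(\mathbf Y)}]=\sum_Y\varepsilon^{|Y|}\Delta_Y$, where $Y$ runs over the subsets of those generations. This polynomial also equals the integral (3.3), computed with the moment sequence $\Psi^n_{p^\varepsilon,\lambda}(M(\delta_b,\lambda))$. By Proposition 4.2(2), it converges to $F_k$ uniformly for small complex $\varepsilon$. Hence, for real $\lambda$,
$$F_{k,j}=\sum_{|Y|=j}\Delta_Y \tag{5.6}$$
whenever the series converges absolutely. We now study this series near $\lambda_1\notin Z_j$.

Consider the subtree spanned by $Y\cup\{o\}$. Its *nodes* are $o$, the points of $Y$ and the branch points. Replace each path between consecutive nodes by an edge $e$, and let $\ell_e\ge1$ be the length of that path. The *shape* of $Y$ consists of:

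- the resulting ordered tree;
- the set of nodes that belong to $Y$;
- for each edge from a node of $Y$ to a descendant, whether its path starts with one of the first $a$ children.

There are finitely many shapes with $|Y|=j$. Fix one, with edge set $E$. At most $\prod_e2b^{\ell_e}$ sets $Y$ have this shape and given lengths.

For each $Y'\subset Y$, the shape determines which nodes are the defects of $\mathbf t(Y')$. In (5.1) and (5.3), replace $\rho^{d(x,y)}$ by the product of variables $t_e$ over the edges between $x$ and $y$. This defines a rational function $\Delta(\lambda,t)$, which equals $\Delta_Y(\lambda)$ when $t_e=\rho^{\ell_e}$. It has two properties.

- *It is even in each $t_e$.* Changing the sign of $t_e$ conjugates each matrix $K$ by a diagonal matrix of signs, and multiplies $w_o$ by the same matrix.
- *It vanishes when $t_e=0$.* In this case $K$ is block diagonal, and $w_o$ vanishes on the nodes separated from $o$ by $e$. So the term indexed by $Y'$ does not depend on which of these nodes belong to $Y'$. At least one of them lies in $Y$, and the alternating sum cancels.

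Take a point $\ell^*$ of the compact space $\{1,2,\dots,\infty\}^E$, and let $E_\infty:=\{e:\ell^*_e=\infty\}$. Suppose first that $E_\infty\ne\emptyset$. Put $t_e=\rho(\lambda)^{\ell_e^*}$ for $e\notin E_\infty$, and leave the other $t_e$ free. When the free variables vanish, each matrix $K$ splits into blocks given by admissible sets with at most $j$ points. These blocks are invertible at $\lambda_1$. So $\Delta$ is holomorphic near $(\lambda_1,0)$, and the two properties give
$$|\Delta|\le C\prod_{e\in E_\infty}|t_e|^2.$$
Since $b|\rho|^2=|\lambda|/b<1$, the terms of (5.6) with lengths in a small neighborhood of $\ell^*$ form a normally convergent series of holomorphic functions near $\lambda_1$. All matrices occurring in these terms are invertible at $\lambda_1$.

If $E_\infty=\emptyset$, then $\{\ell^*\}$ is itself a neighborhood of $\ell^*$. By compactness, the preceding conclusion therefore covers all but finitely many terms of (5.6).

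In the remaining terms, a matrix which is singular at $\lambda_1$ must have size $j+1$. This happens exactly when $k=a$, $Y'=Y$ and $\mathbf t(Y)\in\mathcal R_j(\lambda_1)$. Each element of $\mathcal R_j(\lambda_1)$ arises from exactly one set $Y$ with $|Y|=j$, namely its set of defects other than $o$. This proves the proposition. ∎

## 6. Poles of the coefficients

Many configurations can have the same pole, and their complex residues could cancel. To exclude this we add a distant defect. This produces a sequence of poles whose principal parts are governed by a single meromorphic function, which we can evaluate at $\lambda=b$.

**Proposition 6.1.** *Let $j$ be the smallest integer with $Z_j\ne\emptyset$. Then $Z_j$ has no accumulation point in $U$, and $F_{a,j}$ has a pole in $U\setminus Z_j$.*

*Proof.* The integer $j$ exists by Lemma 5.2, and $j\ge2$. Since $Z_{j-1}=\emptyset$, Lemma 5.3 applied to sets with $j$ points always yields a single cluster. Each determinant has isolated zeros, so $Z_j$ has no accumulation point in $U$.

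Fix $\lambda^*\in Z_j$. By the same lemma there is $r<\infty$ which bounds the diameter of every admissible $D$ with $|D|=j$ and $\det K_D(\lambda^*)=0$.

*Step 1: cores.* A *core* is an ordered rooted tree $\mathbf c$ such that:

- $j$ vertices, its defects, have $a$ children, and all other vertices have $b$ children;
- its root $y$ is the last common ancestor of the defects;
- the matrix $K_{\mathbf c}$ of the defects is singular at $\lambda^*$.

The defects of a core lie within distance $r$ of $y$, so there are finitely many cores. Define meromorphic functions on $\mathcal H$ by
$$\tau_{\mathbf c}:=\frac{\gamma^2}{1-\gamma}\,w_y^{\mathsf T}K_{\mathbf c}^{-1}w_y,\qquad\pi_{\mathbf c}:=\gamma^2\,w_y^{\mathsf T}K_{\mathbf c}^{-2}w_y.$$
At $\lambda=b$ the function $\gamma$ has a simple zero, $K_{\mathbf c}=\mathrm{Id}$ and $w_y^{\mathsf T}w_y>0$. Hence
$$\tau_{\mathbf c}\text{ has a zero of order exactly }2\text{ at }b,\qquad(\pi_{\mathbf c}/\tau_{\mathbf c})(b)=1. \tag{6.1}$$

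A rooted configuration has *type* $(\mathbf c,\ell)$, with $\ell\ge1$, if $o$ is a defect, the subtree at some vertex of generation $\ell$ is $\mathbf c$, and there are no further defects. There are $(a+1)b^{\ell-1}$ rooted configurations of this type. They all have the matrix
$$K_{\mathbf c,\ell}=\begin{pmatrix}1-\gamma&-\gamma\rho^\ell w_y^{\mathsf T}\\-\gamma\rho^\ell w_y&K_{\mathbf c}\end{pmatrix}.$$
The Schur complement formulas give
$$\det K_{\mathbf c,\ell}=(1-\gamma)(1-\rho^{2\ell}\tau_{\mathbf c})\det K_{\mathbf c}, \tag{6.2}$$
$$\operatorname{tr}K_{\mathbf c,\ell}^{-1}=\operatorname{tr}K_{\mathbf c}^{-1}+\frac{1+\rho^{2\ell}\pi_{\mathbf c}}{(1-\gamma)(1-\rho^{2\ell}\tau_{\mathbf c})}. \tag{6.3}$$

*Step 2: candidate poles.* Take a configuration whose set $D$ of defects has $j$ points and satisfies $\det K_D(\lambda^*)=0$. Let $y$ be a leaf of the subtree spanned by $D$. Only one of the $a+1\ge2$ branches at $y$ contains defects. Deleting another branch and rooting at $y$, we obtain a core $\mathbf c_0$ whose root is a defect.

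The function $K_D^{-1}(y,y)=\det K_{D\setminus\{y\}}/\det K_D$ has a pole at $\lambda^*$, because $Z_{j-1}=\emptyset$. By (5.2), so does $\tau_0:=\tau_{\mathbf c_0}$. Apply Hurwitz's theorem to $1/\tau_0-\rho^{2n}$. For large $n$ we get points $\lambda_n\to\lambda^*$ with
$$\rho(\lambda_n)^{2n}\tau_0(\lambda_n)=1.$$
Since $\rho(\lambda^*)\ne0$, we have $\lambda_n\ne\lambda^*$. Hence $\lambda_n\notin Z_j$ for large $n$.

*Step 3: the principal part at $\lambda_n$.* Apply Lemma 5.3 to any sequence of elements of $\mathcal R_j(\lambda_n)$, with $n\to\infty$ along a subsequence. There cannot be a single cluster, because a fixed determinant has isolated zeros. The cluster which is singular at $\lambda^*$ has at least $j$ points. So it has exactly $j$ points, and the remaining defect moves away from it.

Consequently, for large $n$, the defects of every $\mathbf t\in\mathcal R_j(\lambda_n)$ consist of $j$ points whose matrix is singular at $\lambda^*$, and one *remote* defect at distance larger than $r$ from them. The remote defect is unique because $j\ge2$. It lies outside the subtree spanned by the other defects. If we move the root to it, we obtain a configuration of some type $(\mathbf c,\ell)$.

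Conversely, by (6.2), the configurations of type $(\mathbf c,\ell)$ belong to $\mathcal R_j(\lambda_n)$ if and only if
$$\rho(\lambda_n)^{2\ell}\tau_{\mathbf c}(\lambda_n)=1. \tag{6.4}$$
Since $|\rho|<1$, this has at most one solution $\ell=\ell_{\mathbf c}(n)$. Each $\det K_{\mathbf c,\ell}$ has isolated zeros, so these solutions tend to infinity with $n$. In particular, for large $n$ the root of such a configuration is its remote defect.

Pass to a subsequence along which the set $\mathcal C$ of cores for which (6.4) is solvable is constant. Note that $\mathbf c_0\in\mathcal C$ and $\ell_{\mathbf c_0}(n)=n$.

An automorphism of one of the underlying unrooted configurations fixes the remote defect, and also the edge leading from it towards the other defects. As it preserves the cyclic orders, it is the identity. So each unrooted configuration gives exactly $a+1$ rooted ones at each defect, and these are all distinct. The sum of $K^{-1}(o,o)$ over them is $(a+1)\operatorname{tr}K^{-1}$. This equals the sum of $\operatorname{tr}K^{-1}$ over those rooted at the remote defect. Therefore
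$$\sum_{\mathbf t\in\mathcal R_j(\lambda_n)}K^{-1}(o,o)=(a+1)\sum_{\mathbf c\in\mathcal C}b^{\ell_{\mathbf c}-1}\operatorname{tr}K^{-1}_{\mathbf c,\ell_{\mathbf c}}.$$

At $\lambda_n$, the matrices $K_{\mathbf c}$ are invertible and $\tau_{\mathbf c}\ne0$ for $\mathbf c\in\mathcal C$. We combine Proposition 5.4, (5.4) and (6.3) with the identity
$$\frac{1+x\pi}{1-x\tau}=\frac{1+\pi/\tau}{1-x\tau}-\frac\pi\tau.$$
Up to a function holomorphic at $\lambda_n$, we find that $F_{a,j}$ equals
$$\frac{(a+1)g}{\gamma(1-\gamma)}\sum_{\mathbf c\in\mathcal C}b^{\ell_{\mathbf c}-1}\,\frac{1+\pi_{\mathbf c}/\tau_{\mathbf c}}{1-\rho^{2\ell_{\mathbf c}}\tau_{\mathbf c}}. \tag{6.5}$$

*Step 4: absence of cancellation.* Let $\mathbf c\in\mathcal C$. By (6.4), $\tau_{\mathbf c}(\lambda_n)\to\infty$. So $\tau_{\mathbf c}$ has a pole at $\lambda^*$, of some order $k_{\mathbf c}\ge1$. Write $k_0:=k_{\mathbf c_0}$. Taking absolute values in (6.4) gives
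$$k_{\mathbf c}\log|\lambda_n-\lambda^*|=2\ell_{\mathbf c}(n)\log|\rho(\lambda_n)|+O(1).$$
Comparing with the same relation for $\mathbf c_0$, we see that the integers $k_0\ell_{\mathbf c}(n)-k_{\mathbf c}n$ are bounded. Along a further subsequence they equal a constant $s_{\mathbf c}$.

Then $\rho^{2s_{\mathbf c}}\tau_{\mathbf c}^{k_0}=\tau_0^{k_{\mathbf c}}$ at the points $\lambda_n$, and hence on all of $\mathcal H$. Comparing the orders of vanishing at $b$ by (6.1), we get $k_{\mathbf c}=k_0$. Thus $\ell_{\mathbf c}(n)=n+d_{\mathbf c}$ for a constant integer $d_{\mathbf c}$. By (6.4) and the identity theorem again,
$$\rho^{2d_{\mathbf c}}\tau_{\mathbf c}=\tau_0\qquad\text{on }\mathcal H.$$

All denominators in (6.5) therefore coincide, and (6.5) becomes
$$\frac{(a+1)b^{n-1}g}{\gamma(1-\gamma)}\cdot\frac{\Theta}{1-\rho^{2n}\tau_0},\qquad\Theta:=\sum_{\mathbf c\in\mathcal C}b^{d_{\mathbf c}}\Big(1+\frac{\pi_{\mathbf c}}{\tau_{\mathbf c}}\Big).$$
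The function $\Theta$ is meromorphic on $\mathcal H$ and does not depend on $n$. By (6.1), $\Theta(b)=2\sum_{\mathbf c}b^{d_{\mathbf c}}>0$. So $\Theta$ is not identically zero, and $\Theta(\lambda_n)\ne0$ for large $n$ in our subsequence. For these $n$, the function $F_{a,j}$ has a pole at $\lambda_n$. ∎

## 7. Proof of Theorem 3.3

**Proposition 7.1.** *Let $\lambda_0\in(a,b)$. No function $V$ holomorphic near $(0,\lambda_0)\in\mathbb C^2$ satisfies $V(\varepsilon,\lambda)=v_{p^\varepsilon}(\lambda)$ for all small $\varepsilon\ge0$ and all real $\lambda$ near $\lambda_0$.*

*Proof.* Suppose that $V$ exists, and put $P_k:=k-\lambda-(k+\lambda)V$. By (3.1),
$$\varepsilon P_aA_a+(1-\varepsilon)P_bA_b=0.$$
Since $V(0,\lambda)=(b-\lambda)/(b+\lambda)$, we have
$$P_b(0,\lambda)=0,\qquad P_a(0,\lambda)=\frac{2\lambda(a-b)}{b+\lambda}\ne0.$$
Hence $P_b/(\varepsilon P_a)$ is holomorphic near $(0,\lambda_0)$. Using (3.2) and $\lambda_0>1$, we obtain
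$$F_a=Q+Q'F_b$$
for small $\varepsilon>0$ and real $\lambda$ near $\lambda_0$. Here $Q$ and $Q'$ are holomorphic on $\{|\varepsilon|<\varepsilon_0\}\times U$, for some $\varepsilon_0>0$ and some disc $U$ as in Section 5.

Let $j$ be given by Proposition 6.1 for this disc. Denote by $Q_i,Q'_i$ the Taylor coefficients in $\varepsilon$. For real $\lambda\in U$,
$$F_{a,j}=Q_j+\sum_{i=0}^jQ'_{j-i}F_{b,i}.$$
By Proposition 5.4, the right-hand side is holomorphic on the connected set $U\setminus Z_j$. So $F_{a,j}$ has no pole there, which contradicts Proposition 6.1. ∎

*Proof of Theorem 3.3.* Let $I=[\lambda_0-\eta,\lambda_0+\eta]\subset(a,b)$ have rational endpoints, and take $\Omega$ from Proposition 4.2. The Chebyshev coefficients
$$c_k(p):=\frac1{2\pi}\int_0^\pi v_p(\lambda_0+\eta\cos\theta)\cos(k\theta)\,d\theta$$
are holomorphic on $\Omega$ and bounded by $1$.

We use Bernstein's theorem [T, Chapter 8]. A continuous function on $I$ extends holomorphically to a neighborhood of $I$ if and only if its Chebyshev coefficients decay exponentially. In that case its Chebyshev series converges normally in an ellipse around $I$ that depends only on the rate of decay.

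Since $\delta_b\in\mathcal P_I$, the set $B:=\{p^\varepsilon:\varepsilon\in\mathbb C,\ |\varepsilon|\le\varepsilon_0\}$ lies in $\Omega$ for small $\varepsilon_0$. If $\max_B|c_k|$ decayed exponentially, the Chebyshev series would define a function $V$ excluded by Proposition 7.1. Therefore
$$\limsup_{k\to\infty}\,\max_B|c_k|^{1/k}=1.$$
By Lemma A.1, the laws $p\in\mathcal P_I$ for which $v_p$ is analytic on $I$ form a null set. This set has Hausdorff dimension zero if $N=1$.

Discard the union of these sets over the countably many intervals $I$. If $v_p$ is analytic at some point of $[a,\min\{b,m(p)\})$, then it is analytic on one of these intervals $I$ with $p\in\mathcal P_I$. So $p$ has been discarded. ∎

## Appendix A. A lemma on bounded holomorphic functions

**Lemma A.1.** *Let $\Omega\subset\mathbb C^N$ be open and connected, and let $B\subset\Omega$ be compact. Let $c_k$ be holomorphic on $\Omega$, with $|c_k|\le1$ and $\limsup_k\max_B|c_k|^{1/k}=1$. Then*
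$$\mathcal E:=\{z\in\Omega\cap\mathbb R^N:\limsup_k|c_k(z)|^{1/k}<1\}$$
*has Lebesgue measure zero in $\mathbb R^N$. If $N=1$, it has Hausdorff dimension zero.*

*Proof.* Choose $k_1<k_2<\cdots$ such that the plurisubharmonic functions $u_i:=k_i^{-1}\log|c_{k_i}|\le0$ satisfy $\max_Bu_i\ge-2^{-i}$.

By the sub-mean inequality, the average of $|u_i|$ over a ball in $\Omega$ is at most the value of $|u_i|$ at its center. In turn, a bound on this average provides, in each smaller ball of comparable radius, a point where $|u_i|$ obeys a comparable bound. Start from a maximum point of $u_i$ on $B$ and follow finite chains of balls. For every compact $B'\subset\Omega$ this gives $\int_{B'}|u_i|\le C(B')\,2^{-i}$.

So $u:=\sum_iu_i$ is locally integrable. It is plurisubharmonic, as a decreasing limit of such functions, and $u=-\infty$ on $\mathcal E$.

For $N=1$ the set $\{u=-\infty\}$ is polar, hence of Hausdorff dimension zero (see [R]). For general $N$ we show by induction that a plurisubharmonic function on a polydisc is identically $-\infty$ if it equals $-\infty$ on a subset of $\mathbb R^N$ of positive measure. By Fubini's theorem and the case $N=1$, we have $u(x',\cdot)\equiv-\infty$ for a set of $x'\in\mathbb R^{N-1}$ of positive measure. The induction hypothesis then gives $u(\cdot,z_N)\equiv-\infty$ for every $z_N$. Since our $u$ is locally integrable, $\mathcal E$ is null. ∎

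## Appendix B. Proof of Theorem 3.2

Bounds of the form (3.4) define the Gevrey class $2$. This class is stable under products and under division by non-vanishing functions. Since $\sum_kkp_k<\infty$, wherever (3.1) applies it suffices to prove the required bounds for the $A_k$, uniformly in $k$.

*Step 1: Gevrey bounds when $p_0=0$.* Let $k\ge1$. Define $A_k^{(n)}$ and $\varphi_n$ as $A_k$ and $\varphi$, with $\beta^{(n)}$ in place of $\beta$. By Lemma 4.1, uniformly for $\lambda\le\Lambda<m$,
$$0\le\varphi-\varphi_n\le\epsilon_n:=\min\{1,(1-c)^n/c\}.$$
For $\lambda<1$, induction in (2.1) gives $\beta^{(n)}\ge\beta\ge1-\lambda$. So (3.2)–(3.3) remain valid in this range, also for the truncated quantities. For $\lambda\ne1$ we get
$$|A_k^{(n)}-A_k|\le|\lambda-1|\int_0^\infty e^{-(\lambda-1)s}\varphi^k\,(\varphi-\varphi_n)\,ds.$$
For $\lambda>1$ this is at most $\epsilon_n$. For $\lambda<1$ we use $\varphi^k\le e^{-(1-\lambda)s}$ and $\varphi-\varphi_n\le\sqrt{\epsilon_n}\,e^{-(1-\lambda)s/2}$. At $\lambda=1$ both $A_k^{(n)}$ and $A_k$ equal $1/(k+1)$. In all cases,
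$$|A_k^{(n)}-A_k|\le2\sqrt{\epsilon_n}. \tag{B.1}$$

Now let $\lambda$ be complex, with $\vartheta:=|\arg\lambda|<\pi/(4(n+1))$. Put $\alpha^{(i)}:=\lambda-1+\beta^{(i)}$, so that $\alpha^{(0)}=\lambda$. The recursion (2.1) reads
$$\frac1{\beta^{(i+1)}}=1+\frac\lambda{\beta^{(i)}_1+\dots+\beta^{(i)}_\nu},\qquad\frac\lambda{\alpha^{(i+1)}}=1+\frac1{\alpha_1^{(i)}+\beta_2^{(i)}+\dots+\beta_\nu^{(i)}}.$$
For $s<\pi/2$, the sector $\{z\ne0:|\arg z|\le s\}$ contains $1$ and is stable under sums and inversion. By induction, $|\arg\beta^{(i)}|\le i\vartheta$ and $|\arg\alpha^{(i)}|\le(i+1)\vartheta$ for $i\le n$. Hence
$$\operatorname{Re}\big(\beta_0^{(n)}+\alpha_1^{(n)}+\beta_2^{(n)}+\dots+\beta_k^{(n)}\big)\ge|\beta_0^{(n)}|/\sqrt2.$$
So $A_k^{(n)}$ is holomorphic and bounded by $\sqrt2$ for $|\arg\lambda|<\pi/(4(n+1))$.

Fix a compact $J\subset(0,m)$ and a small $\eta>0$. On the disc of radius $\eta/(n+2)$ around a point of $J$, the difference $A_k^{(n+1)}-A_k^{(n)}$ is bounded by $2\sqrt2$. On the real diameter it is exponentially small in $n$, by (B.1). Apply the two-constants theorem [R, Section 4.3] to the upper and lower half-discs. It bounds the difference by $Ce^{-c'n}$ on the disc of half the radius.

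Since $A_k^{(0)}=1/(\lambda+k)$, Cauchy's estimates show that $A_k$ is smooth and that, uniformly in $k\ge1$,
$$\sup_J|\partial_\lambda^iA_k|\le C\,i!\sum_{n\ge0}\Big(\frac{2(n+2)}\eta\Big)^ie^{-c'n}\le C_1^{i+1}(i!)^2.$$

*Step 2: analyticity when $p_0=0$.* Let $0<\lambda_0<m_1$. Choose $\zeta\in(\lambda_0/m_1,1)$ so close to $\lambda_0/m_1$ that $\lambda_0+m_1-(m_1+1)\zeta>0$. For $\lambda$ in a small complex disc around $\lambda_0$,
$$\frac{|\lambda|}{\operatorname{Re}\lambda+m_1(1-\zeta)}\le\zeta.$$
By (2.1) and induction, $|1-\beta^{(n)}|\le\zeta$ on this disc for all $n$.

The denominator in $A_k^{(n)}$ then has real part at least $\operatorname{Re}\lambda+k-(k+1)\zeta$. This is bounded below by a positive constant for $k\ge m_1$. By Vitali's theorem, the $A_k$ with $k\ge m_1$ extend to uniformly bounded holomorphic functions on the disc. For $p_0=0$, Steps 1 and 2 prove the theorem on $(p_1,m)$, where (3.1) applies.

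*Step 3: trees with leaves.* Let $p_0>0$. Conditionally on survival, the vertices with infinitely many descendants form a Galton–Watson tree with generating function $(f(q+(1-q)s)-q)/(1-q)$. Its law $\hat p$ has mean $m$, with $\hat p_0=0$ and $\hat p_1=\lambda_c>0$. Let $\hat A_k$ be the corresponding functions. Finite subtrees contribute zero to (2.1), so
$$A_k=(1-q)\sum_{i=0}^k\binom ki(1-q)^iq^{k-i}\hat A_i.$$
Steps 1 and 2 apply to $\hat A_i$ for $i\ge1$.

For $i=0$, we use the following consequence of (2.1):
$$\frac{\lambda\beta}{\lambda-1+\beta}=\frac S{\lambda-1+S}.$$
Take expectations under $\hat p$. For $\lambda\in(\lambda_c,m)$ we have $\hat A_0<\infty$ by Proposition 3.1, and we obtain
$$(\lambda-\lambda_c)\hat A_0=\sum_{k\ge2}k\,\hat p_k\,\hat A_{k-1}.$$
Thus $\hat A_0$ is of Gevrey class $2$ on $(\lambda_c,m)$ and analytic on $(\lambda_c,1)$. This proves the theorem for $p_0>0$.

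*Step 4: small $\lambda$ when $p_0=0$.* It remains to cover $(0,p_1]$. We show that $v$ is analytic on $(0,1)$ by a standard regeneration argument.

Call $n\ge1$ a regeneration time if $X_n$ has not been visited before and its parent is not visited afterwards. Let $\sigma$ be the first such time, and let $\mathcal N$ be the event that $e_*$ is never visited. Under the annealed law,
$$v=\frac{\mathbb E[\,|X_\sigma|\mid\mathcal N]}{\mathbb E[\sigma\mid\mathcal N]}$$
by [LPP1]. Let $E_n$ be the event that the path stopped at time $n$ avoids $e_*$ and has $n$ as its first regeneration time. The branching property gives
$$\mathbb P(\sigma=n,\ |X_n|=\ell\mid\mathcal N)=\mathbb P(E_n,\ |X_n|=\ell).$$

Fix $\lambda_0<1$. As in [BFS], couple the increments of $|X_n|$ so that they dominate those of a walk on $\mathbb Z$ which steps up with probability $1/(1+\lambda_0)>1/2$. The first regeneration time of that walk has an exponential tail, and it is a regeneration time for $X$. Hence $\mathbb P(E_n)\le Ce^{-c'n}$ at $\lambda_0$.

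For complex $\lambda$ near $\lambda_0$, each transition probability has modulus at most $e^{c'/2}$ times its value at $\lambda_0$, uniformly in the number of children. Therefore the series
$$\sum_n\mathbb E\big[|X_n|\mathbf 1_{E_n}\big]\qquad\text{and}\qquad\sum_nn\,\mathbb P(E_n)$$
extend to normally convergent series of holomorphic functions near $\lambda_0$. The second is positive at $\lambda_0$, and their quotient is $v$ for real $\lambda$. ∎
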